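\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cut}{cut}

\begin{document}
\title[$\sigma_k$ Yamabe problem: sharp volume comparison]{$\sigma_{k}$ Yamabe problem for $k\geq n/2$: sharp volume comparison and compactness of the moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete $n$-manifold whose Schouten tensor lies in the cone $\Gamma_k^+$, $k\ge n/2$, and whose $\sigma_k$ curvature is at least that of the unit sphere, is compact and has volume at most that of the unit sphere. This settles the maximal volume problem of Gursky and Viaclovsky in all dimensions. We also prove a differentiable sphere theorem, and we show that smooth or conic metrics of this kind with volume bounded below subconverge in the Gromov--Hausdorff sense without loss of volume.
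\end{abstract}

\maketitle

\section{Introduction}

In this paper, we prove the analogues of the theorems of Myers and Bishop for the $\sigma_k$ curvature. We use them to control the moduli space of constant $\sigma_k$ metrics on all manifolds of a given dimension at once.

We first fix notation and recall the background. Manifolds are connected, without boundary, and of dimension $n\ge3$. The Schouten tensor of $(M,g)$ is
\[
A_g=\frac1{n-2}\Big(Ric-\frac{R}{2(n-1)}g\Big),
\]
and $\lambda(A_g)$ is the vector of its eigenvalues. Let $\sigma_j$ be the $j$-th elementary symmetric function and
\[
\Gamma_k^+=\{\lambda\in\mathbb R^n:\ \sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.
\]
We call $g$ \emph{$k$-admissible} if $\lambda(A_g)\in\Gamma_k^+$ at every point. It is convenient to use the normalized curvature
\[
s_k=2^k\binom nk^{-1}\sigma_k(\lambda(A_g)),
\]
which equals $1$ on the unit sphere $S^n$. We write $|S^n|$ for the volume of $S^n$.

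The $\sigma_k$ Yamabe problem of Viaclovsky \cite{V1} asks for a $k$-admissible metric with $s_k=1$ in a given conformal class. For $k\ge n/2$ it is solvable on a closed manifold whenever the class contains a $k$-admissible metric, by the work of Chang--Gursky--Yang \cite{CGY1}, Gursky--Viaclovsky \cite{GV2} and Li--Nguyen \cite{LN}. Much less is known about the geometry of the solutions when the conformal class varies or the metric is singular.

For $k=n/2$, the radial singular solutions found by Chang--Han--Yang \cite{CHY} have two conic points and are called footballs. By Han--Li--Teixeira \cite{HLT}, they model the isolated singularities of conformally flat solutions. Fang and Wei \cite{FW1,FW2} studied the moduli space of conic solutions on $S^4$. They proved in \cite{FW2} that if the volumes are bounded below and the cone orders approach a critical set, then a subsequence converges to a sphere or a football. They showed that the volume is lower semicontinuous in this limit, and allowed for a loss of volume. Their analysis rests on the volume bound given by the Gauss--Bonnet--Chern formula.

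No such formula is available for a general metric when $n\ge5$. The question of what replaces it goes back to Gursky and Viaclovsky \cite{GV1}, who introduced the following invariant.

\begin{defn}
Let $\mathcal M^n_k$ be the class of complete $k$-admissible $n$-manifolds with $s_k\ge1$. If $M$ is closed and $[g]$ contains a $k$-admissible metric, the \emph{$k$-maximal volume} of $[g]$ is
\[
\Lambda_k(M,[g])=\sup\{\Vol(M,\tilde g):\ \tilde g\in[g],\ (M,\tilde g)\in\mathcal M^n_k\}.
\]
\end{defn}

\begin{thm}[\cite{GV1}]\label{thm:GV}
If $k>n/2$, then $\Lambda_k<\infty$. If $n=3$ or $4$ and $k\ge2$, then $\Lambda_k\le|S^n|$.
\end{thm}

They also showed that the strict inequality $\Lambda_k<|S^n|$ yields a solution of the $\sigma_k$ Yamabe problem, just as Aubin's inequality does for the scalar curvature. This leaves the problem of whether $\Lambda_k\le|S^n|$ for all $n$ and all $k\ge n/2$, with equality only for the conformal sphere; see also the survey \cite{V2}.

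The proof for $n=3$ uses Bray's volume comparison theorem \cite{Br}. The proof for $n=4$ uses Gursky's inequality \cite{Gu}
\begin{equation}\label{eq:gursky}
\int_M s_2\,dv\le|S^4|.
\end{equation}
For locally conformally flat manifolds see \cite{GVW,GW}. In general, Guan--Viaclovsky--Wang \cite{GVW} proved that
\[
Ric\ge\frac{2k-n}{2k-2}\,(n-1)g\qquad\text{on }\mathcal M^n_k .
\]
Bishop's theorem therefore misses the sharp volume by the factor $(\frac{2k-2}{2k-n})^{n/2}$, and for $k=n/2$ it gives no bound.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $n\ge3$ and $n/2\le k\le n$.
\begin{enumerate}
\item Every $(M,g)\in\mathcal M^n_k$ is compact and satisfies
\[
\Vol(M,g)\le|S^n|.
\]
Equality holds if and only if $(M,g)$ is the unit sphere.
\item Every closed $k$-admissible manifold satisfies
\begin{equation}\label{eq:main}
\Vol(M,g)^2\le|S^n|\int_M s_k^{-\frac n{2k}}\,dv .
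\end{equation}
Equality holds if and only if $(M,g)$ is a round sphere.
\end{enumerate}
\end{thm}

The range of $k$ is optimal. For $k<n/2$ the products $S^{n-1}\times S^1(L)$ are $k$-admissible, with $s_k$ constant and independent of $L$.

The volume bound is also stable. Let $Y(M,[g])$ denote the Yamabe constant.

\begin{thm}\label{thm:sphere}
For $n\ge 3$ and $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ with the following property. If $k\ge n/2$, $(M,g)\in\mathcal M^n_k$ and $\Vol(M,g)\ge(1-\delta)|S^n|$, then $M$ is diffeomorphic to $S^n$, and
\[
d_{GH}\big((M,g),S^n\big)<\epsilon,\qquad Y(M,[g])>Y(S^n)-\epsilon .
\]
\end{thm}

This answers the problem above in full.

\begin{cor}\label{cor:Lambda}
Let $k\ge n/2$, and let $[g]$ be a conformal class on a closed manifold $M^n$ containing a $k$-admissible metric. Then
\[
\Lambda_k(M,[g])\le\frac{|S^n|}{|\pi_1(M)|}.
\]
Moreover, $\Lambda_k(M,[g])=|S^n|$ if and only if $(M,[g])$ is the conformal sphere. There is $\delta_n>0$ such that $\Lambda_k(M,[g])>(1-\delta_n)|S^n|$ implies that $M$ is diffeomorphic to $S^n$.
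\end{cor}

The last statement is a conformally invariant sphere theorem in every dimension. For a theorem of this type in dimension four, see \cite{CGY2}.

We now return to the moduli space in the case $k=n/2$, where the diameter can be arbitrarily large. Let $(M,g_0)$ be closed. A metric $g=e^{2u}g_0$, smooth on $M\setminus\{p_1,\dots,p_q\}$, is called \emph{conic} if near each $p_i$
\[
u=\beta_i\ln d_{g_0}(\cdot,p_i)+v_i,\qquad -1<\beta_i<0,\quad v_i\text{ bounded}.
\]
We allow $q=0$.

\begin{thm}\label{thm:compact}
Let $n=2k\ge4$. Consider conic metrics on closed $n$-manifolds which are $k$-admissible and satisfy $s_k\ge1$ away from the conic points.
\begin{enumerate}
\item Each such metric satisfies $\Vol(M,g)\le|S^n|$ and
\begin{equation}\label{eq:voldiam}
\Vol(M,g)\,\diam(M,g)^{\frac n{n-2}}\le C(n).
\end{equation}
If $v_i$ is continuous at $p_i$, then also $\Vol(M,g)\le C(n)(1+\beta_i)$.
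\item Every sequence $(M_l,g_l)$ of such metrics with $\inf_l\Vol(M_l,g_l)>0$ has a subsequence converging in the Gromov--Hausdorff sense to a compact length space $X$, and along it
\[
\mathcal H^n(X)=\lim_{l\to\infty}\Vol(M_l,g_l).
\]
\end{enumerate}
\end{thm}

Footballs show that the exponent in \eqref{eq:voldiam} and the order $1+\beta_i$ are optimal. Nothing is assumed about the topology, the conformal class, or the number and position of the conic points. In particular, for admissible metrics the loss of volume allowed in \cite{FW2} does not occur under Gromov--Hausdorff convergence.

When $n=4$ and $k=2$, inequality \eqref{eq:main} follows from \eqref{eq:gursky} by the Cauchy--Schwarz inequality. In higher dimensions this approach cannot work.

\begin{prop}\label{prop:fail}
If $n=2k\ge6$, then every $C^2$ neighborhood of the metric of $S^n$ contains a $k$-admissible metric with $\int s_k\,dv>|S^n|$.
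\end{prop}

Our proofs do not solve any equation. The first key point is the pointwise inequality
\begin{equation}\label{eq:point}
\det\Big(\frac{Ric}{n-1}\Big)\ge s_k^{n/k}\qquad\text{on }\Gamma_k^+,\quad k\ge n/2 .
\end{equation}
It is an equality exactly where the metric is Einstein. Thus, although the least Ricci eigenvalue may be small, the product of all the eigenvalues has the sharp lower bound. We obtain \eqref{eq:point} by differentiating the characteristic polynomial of $A_g$ repeatedly. Each step uses the description of a derivative as a compression, which Malamud \cite{Ma} and Pereira \cite{Pe} used to prove majorization in the opposite direction.

The second key point is that an average over the geodesic flow sees all Ricci eigenvalues. The idea of improving Bishop's theorem in this way is due to Brown and Freedman \cite{BF}. The resulting bound of the volume by $\det Ric$, Proposition \ref{prop:det} below, is not claimed as new: to our knowledge it is due to Kwong \cite{Kw}. We include a short proof, so nothing here depends on these two references. That bound does not control the diameter. For \eqref{eq:voldiam} we average over long geodesics only, and we use the fact that on $\Gamma^+_{n/2}$ at most one Ricci eigenvalue can degenerate.

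We do not determine the best constants in \eqref{eq:voldiam} or in the bound by $1+\beta_i$. It is natural to ask whether footballs are extremal in all even dimensions.

The paper is arranged as follows. Section 2 contains the estimates along geodesics. Section 3 collects the convergence theorems that we quote, proves \eqref{eq:point}, and smooths conic points. Section 4 contains the proofs of the results stated above.

\section{Analysis along geodesics}

In this section $(M,g)$ is complete with $Ric\ge0$. From now on, $c$ and $C$ are positive constants depending only on $n$, unless stated otherwise.

Let $SM$ be the unit tangent bundle. Let $\mu$ be its Liouville measure, the product of $dv$ and the standard measure on the unit spheres. The geodesic flow $\varphi_t$ preserves $\mu$. For $v\in SM$, let $\cut(v)$ be the distance to the cut point in the direction $v$, and put
\[
\kappa(v)=\frac{Ric(v,v)}{n-1}.
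\]
Let $J(v,t)$ be the volume density in polar coordinates. On $(0,\cut(v))$ the function $y=J(v,\cdot)^{1/(n-1)}$ is positive and satisfies the standard relations
\begin{equation}\label{eq:jacobi}
y''+\kappa(\varphi_tv)\,y\le0,\qquad y=t+O(t^3),\qquad y'=1+O(t^2).
\end{equation}
In particular, $J(v,t)\le t^{n-1}$.

For $a\in\mathbb R$, let $\sn_a$ solve $\sn_a''+a\sn_a=0$ with $\sn_a(0)=0$ and $\sn_a'(0)=1$. Variation of constants gives
\begin{equation}\label{eq:da}
\partial_a\sn_a(L)=-\int_0^L\sn_a(t)\sn_a(L-t)\,dt .
\end{equation}
Hence, for $0<t\le L$, the function $a\mapsto\sn_a(t)$ is positive and decreasing on $(-\infty,\pi^2/L^2)$. For $t=L$ it maps this interval onto $(0,\infty)$. For $0<t<L$ define
\[
\phi(a,t,L)=\begin{cases}(n-1)\sn_a(L)^{n-2}\sn_a(t)\sn_a(L-t),& a<\pi^2/L^2,\\ 0,& a\ge\pi^2/L^2,\end{cases}
\]
and
\[
\Phi(b,t,L)=\int_b^\infty\phi(a,t,L)\,da .
\]
The function $\phi$ is nonnegative, continuous and nonincreasing in $a$. So $\Phi$ is nonnegative and convex in $b$. By \eqref{eq:da},
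\begin{equation}\label{eq:Phi}
\int_0^L\Phi(b,t,L)\,dt=\begin{cases}\sn_b(L)^{n-1},& b<\pi^2/L^2,\\ 0,& b\ge\pi^2/L^2.\end{cases}
\end{equation}

\begin{lem}\label{lem:ode}
For $v\in SM$ and $0<L<\cut(v)$,
\[
J(v,L)\le\int_0^L\Phi\big(\kappa(\varphi_tv),t,L\big)\,dt .
\]
\end{lem}

\begin{proof}
Write $\kappa(t)=\kappa(\varphi_tv)$. Choose $a<\pi^2/L^2$ with $\sn_a(L)=y(L)$, and put
\[
w=\frac{y'}y-\frac{\sn_a'}{\sn_a}.
\]
By \eqref{eq:jacobi}, $w=O(t)$ and $(\sn_a^2w)'\le\sn_a^2\,(a-\kappa-w^2)$. Therefore
\[
w(\tau)\le\frac1{\sn_a(\tau)^2}\int_0^\tau\sn_a(t)^2(a-\kappa(t))\,dt .
\]
We integrate over $\tau\in(0,L)$ and use
\[
\int_0^Lw=\ln\frac{y(L)}{\sn_a(L)}=0,\qquad
\int_t^L\frac{d\tau}{\sn_a(\tau)^2}=\frac{\sn_a(L-t)}{\sn_a(t)\sn_a(L)}.
\]
This gives $\int_0^L\sn_a(t)\sn_a(L-t)(a-\kappa(t))\,dt\ge0$, that is,
\begin{equation}\label{eq:sign}
\int_0^L\phi(a,t,L)\,(a-\kappa(t))\,dt\ge0 .
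\end{equation}
By convexity,
\[
\Phi(\kappa(t),t,L)\ge\Phi(a,t,L)+\phi(a,t,L)(a-\kappa(t)).
\]
By \eqref{eq:Phi} and \eqref{eq:sign}, the integral of the right hand side over $(0,L)$ is at least $\sn_a(L)^{n-1}=J(v,L)$.
\end{proof}

\begin{prop}[cf. \cite{Kw}]\label{prop:det}
If $M$ is closed and $Ric>0$, then
\[
\Vol(M,g)^2\le|S^n|\int_M\det\Big(\frac{Ric}{n-1}\Big)^{-1/2}dv .
\]
\end{prop}

\begin{proof}
We compute the volume in polar coordinates about every point. Then we apply Lemma \ref{lem:ode}, the invariance of $\mu$, and \eqref{eq:Phi}:
\begin{align*}
\Vol(M,g)^2&=\int_{SM}\int_0^{\cut(v)}J(v,L)\,dL\,d\mu\\
&\le\int_0^\infty\int_0^L\int_{SM}\Phi\big(\kappa(\varphi_tv),t,L\big)\,d\mu\,dt\,dL\\
&=\int_{SM}\int_0^\infty\int_0^L\Phi\big(\kappa(v),t,L\big)\,dt\,dL\,d\mu\\
&=\int_{SM}\int_0^{\pi/\sqrt{\kappa(v)}}\sn_{\kappa(v)}(L)^{n-1}\,dL\,d\mu\\
&=\frac{|S^n|}{|S^{n-1}|}\int_{SM}\kappa^{-n/2}\,d\mu .
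\end{align*}
For a positive definite form $Q$ on $\mathbb R^n$, computing the volume of $\{Q\le1\}$ in polar coordinates gives
\[
\int_{S^{n-1}}Q(v,v)^{-n/2}=|S^{n-1}|(\det Q)^{-1/2}.
\]
We apply this in each tangent space.
\end{proof}

The next estimate says that a long manifold has many directions of small Ricci curvature.

\begin{lem}\label{lem:long}
Let $p,z\in M$ with $D=d(p,z)>0$, and let $B=B(p,2D)$. Let $Z$ be the set of unit vectors $v$ based in $B$ with $\kappa(v)\le16\pi^2D^{-2}$. Then
\[
\Vol(B)^2\le C\,D^n\mu(Z).
\]
\end{lem}

\begin{proof}
Let $B_1=B(p,D/4)$ and $B_2=B(z,D/4)$. Since $B\subset B(z,3D)$, the Bishop--Gromov inequality shows that both balls have volume at least $12^{-n}\Vol(B)$.

Put $\ell=D/2$, and let $W$ be the set of unit vectors $v$ based in $B_1$ with $\cut(v)\ge\ell$. The distance from a point of $B_1$ to a point of $B_2$ lies between $\ell$ and $3\ell$. Since $J(v,L)\le L^{n-1}$,
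\begin{equation}\label{eq:W}
\Vol(B_1)\Vol(B_2)\le(3\ell)^n\mu(W).
\end{equation}
For $v\in W$, the second variation formula gives
\[
\int_0^\ell\kappa(\varphi_tv)\sin^2\frac{\pi t}\ell\,dt\le\frac{\pi^2}{2\ell}.
\]
As $\kappa\ge0$, we get $\int_{\ell/4}^{3\ell/4}\kappa(\varphi_tv)\,dt\le\pi^2/\ell$. By Chebyshev's inequality, $\kappa(\varphi_tv)\le4\pi^2/\ell^2$ on a subset of $[\ell/4,3\ell/4]$ of measure at least $\ell/4$. For such $t$ we have $\varphi_tv\in Z$. Hence
\[
\frac\ell4\,\mu(W)\le\int_0^\ell\mu(\varphi_t^{-1}Z)\,dt=\ell\,\mu(Z).
\]
Together with \eqref{eq:W}, this proves the lemma.
\end{proof}

\section{Technical preparation}

We begin with the known convergence results that we need. They are used for Theorem \ref{thm:sphere}, Corollary \ref{cor:Lambda} and Theorem \ref{thm:compact}(2), but not for Theorem \ref{thm:main}. We write $\rho_1\le\dots\le\rho_n$ for the eigenvalues of $Ric$.

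\begin{thm}\label{thm:cited}
Let $(M_l,g_l)$ be closed $n$-manifolds with $Ric\ge0$, with diameters bounded above and volumes bounded below by positive constants. After passing to a subsequence, they converge in the Gromov--Hausdorff sense to a compact length space $X$, and the following hold.
\begin{enumerate}
\item[(a)] (Cheeger--Colding \cite{CC}.) The volume measures converge to $\mathcal H^n$ on $X$. If $X$ is a closed smooth Riemannian $n$-manifold, then $M_l$ is diffeomorphic to $X$ for large $l$.
\item[(b)] (Ketterer \cite{Ke2}.) If $\int_{M_l}(n-1-\rho_1)_+^p\,dv\to0$ for some $p>n/2$, then $(X,\mathcal H^n)$ is an $RCD(n-1,n)$ space.
\item[(c)] (Ketterer \cite{Ke1}, De Philippis--Gigli \cite{DG}.) If $(X,\mathcal H^n)$ is an $RCD(n-1,n)$ space and $\mathcal H^n(X)=|S^n|$, then $X$ is isometric to $S^n$.
\item[(d)] (Nobili--Violo \cite{NV}.) For a constant $b>0$, the numbers
\[
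\inf_{f\ne0}\frac{\int_{M_l}(|\nabla f|^2+bf^2)\,dv}{\|f\|^2_{L^{2n/(n-2)}}}
\]
converge to the corresponding infimum on $(X,\mathcal H^n)$.
\end{enumerate}
\end{thm}

Statement (c) is obtained by applying the Euclidean volume rigidity of \cite{DG} to the cone over $X$, which is an $RCD(0,n+1)$ space by \cite{Ke1}.

We turn to the algebra. For $\xi\in\mathbb R^d$, let $E_j(\xi)=\binom dj^{-1}\sigma_j(\xi)$. Let $\xi'\in\mathbb R^{d-1}$ be the vector of roots of the derivative of $\prod_i(t-\xi_i)$. Comparing coefficients, we have
\begin{equation}\label{eq:Ej}
E_j(\xi')=E_j(\xi),\qquad 1\le j\le d-1 .
\end{equation}

\begin{lem}\label{lem:step}
Let $d\ge3$, $\xi\in\mathbb R^d$ and $m=E_1(\xi)$. There is a $d\times(d-1)$ matrix $P$ with nonnegative entries, row sums $1$ and column sums $\frac d{d-1}$, such that
\begin{equation}\label{eq:step}
\frac{d-2}{d-1}(\xi_i-m)=\sum_{j=1}^{d-1}P_{ij}(\xi_j'-m),\qquad 1\le i\le d.
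\end{equation}
If the $\xi_i$ are not all equal, then some row of $P$ gives positive weight to two distinct values $\xi'_j$.
\end{lem}

\begin{proof}
Let $X=\operatorname{diag}(\xi)$ and $\nu=d^{-1/2}(1,\dots,1)$. Let $X'$ be the compression of $X$ to $\nu^\perp$. By Cramer's rule,
\[
\frac{\det(t-X')}{\det(t-X)}=\langle(t-X)^{-1}\nu,\nu\rangle=\frac1d\sum_i\frac1{t-\xi_i}.
\]
So the eigenvalues of $X'$ are the $\xi_j'$. Let $\{\eta_j\}$ be a corresponding orthonormal basis of $\nu^\perp$. The vectors
\[
f_i=\sqrt{\frac d{d-1}}\Big(e_i-\frac{\nu}{\sqrt d}\Big)\in\nu^\perp
\]
have unit length, and $\sum_if_i\otimes f_i$ is $\frac d{d-1}$ times the identity of $\nu^\perp$. Hence $P_{ij}=\langle f_i,\eta_j\rangle^2$ has the required row and column sums. Moreover,
\[
\sum_jP_{ij}\xi'_j=\langle Xf_i,f_i\rangle=\frac{(d-2)\xi_i+m}{d-1},
\]
which is \eqref{eq:step}.

Suppose that each row of $P$ gives weight to only one value. Then each $f_i$ is an eigenvector of $X'$. No two of the $f_i$ are orthogonal, so they have the same eigenvalue. By the last formula, the $\xi_i$ are all equal.
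\end{proof}

The next proposition is the main algebraic ingredient. Part (b), and the positivity in part (a), are known \cite{GVW}; they come out of the same proof.

\begin{prop}\label{prop:alg}
Let $k\ge n/2$, and suppose that $\lambda(A_g)\in\Gamma_k^+$ at a point. Put $\Delta=\det(Ric/(n-1))$. At this point the following hold.
\begin{enumerate}
\item[(a)] $\rho_1>0$ and $\Delta\ge s_k^{n/k}$, with equality if and only if $Ric$ is a multiple of $g$.
\item[(b)] $R\ge n(n-1)s_k^{1/k}$ and $\rho_1\ge\frac{2k-n}{2k-2}\cdot\frac Rn$.
\item[(c)] If $n=2k$, then $\rho_2\ge\frac R{n(n-1)}$ and $s_k\le C\rho_1R^{k-1}$.
\item[(d)] For each $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ such that $s_k\ge1$ and $\Delta\le1+\delta$ imply $\rho_1\ge n-1-\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $k\ge2$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $A_g$ and $m=E_1(\lambda)$, so that $R=2n(n-1)m$. Define $\lambda^{(n)}=\lambda$ and $\lambda^{(d-1)}=(\lambda^{(d)})'$. For $k\le d\le n$, put
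\[
x^{(d)}_i=m+\frac{k-1}{d-1}\big(\lambda_i^{(d)}-m\big).
\]
Each $x^{(d)}\in\mathbb R^d$ has arithmetic mean $m$.

We have $x^{(k)}=\lambda^{(k)}$. By \eqref{eq:Ej}, all elementary symmetric functions of this vector are positive. So its entries are positive, and their product is $E_k(\lambda)=2^{-k}s_k$.

For $k<d\le n$, multiplying \eqref{eq:step} by $\frac{k-1}{d-2}$ gives
\begin{equation}\label{eq:avg}
x_i^{(d)}=\sum_jP_{ij}\,x_j^{(d-1)},
\end{equation}
where $P$ is the matrix associated with $\lambda^{(d)}$. By induction, all $x^{(d)}$ have positive entries. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\frac1d\sum_i\ln x_i^{(d)}\ge\frac1d\sum_{i,j}P_{ij}\ln x_j^{(d-1)}=\frac1{d-1}\sum_j\ln x_j^{(d-1)} .
\end{equation}
Writing $G$ for the geometric mean, we conclude that
\begin{equation}\label{eq:GM}
m\ge G(x^{(n)})\ge G(x^{(k)})=\tfrac12s_k^{1/k}.
\end{equation}

Since $\rho_i=(n-2)\lambda_i+nm$, we have
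\begin{equation}\label{eq:rho}
\frac{\rho_i}{2(n-1)}=\theta x_i^{(n)}+(1-\theta)m,\qquad\theta=\frac{n-2}{2k-2}.
\end{equation}
The hypothesis $k\ge n/2$ means exactly that $\theta\le1$. Thus $\rho_1>0$, and (b) follows from \eqref{eq:GM} and \eqref{eq:rho}. By the concavity of $G$,
\[
\tfrac12\Delta^{1/n}\ge\theta\,G(x^{(n)})+(1-\theta)m\ge G(x^{(n)})\ge\tfrac12s_k^{1/k}.
\]
If the $\lambda_i$ are all equal, then equality holds throughout. Suppose they are not. If $\theta<1$, the second inequality is strict. If $\theta=1$, then $k<n$, and \eqref{eq:jensen} is strict for $d=n$ by the last statement of Lemma \ref{lem:step}. This proves (a).

Now let $n=2k$, so that $\rho_i=2(n-1)x_i^{(n)}$. By Rolle's theorem, $\lambda_2\ge\min_j\lambda_j^{(n-1)}$. The positivity of $x^{(n-1)}$ then gives $(k-1)(\lambda_2-m)>-(n-2)m$. Hence $x_2^{(n)}>m/(n-1)$, that is, $\rho_2>2m$. By \eqref{eq:avg},
\[
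x_1^{(n)}\ge\min_jx_j^{(k)}\ge\frac{2^{-k}s_k}{(km)^{k-1}},
\]
since each entry of $x^{(k)}$ is at most $km$. This proves (c).

Finally, suppose that $s_k\ge1$. If $k>n/2$, then $\Delta\ge cR^n$ by (b). If $k=n/2$, then $\Delta\ge c\rho_1R^{n-1}\ge cR^{n/2}$ by (c). Since $0<\rho_i<R$, the set
\[
\{\lambda\in\Gamma_k^+:\ s_k\ge1,\ \Delta\le2\}
\]
is compact. By (a), on this set $\Delta\ge1$, with equality only when all $\rho_i$ equal $n-1$. This proves (d).
\end{proof}

We end this section by showing that conic points can be smoothed without lowering the bound on the curvature.

\begin{lem}\label{lem:smooth}
Let $g$ be a conic metric as in Theorem \ref{thm:compact}. For small $\delta>0$ there is a smooth metric $g_\delta\le g$ with $(M,g_\delta)\in\mathcal M^n_k$, which equals $g$ outside the $g_0$-balls of radius $\delta$ about the $p_i$. As $\delta\to0$, $\Vol(M,g_\delta)\to\Vol(M,g)$ and $d_{g_\delta}\to d_g$ uniformly.
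\end{lem}

\begin{proof}
In this proof, derivatives and eigenvalues refer to $g_0$, and constants may depend on $g$ and $g_0$. For a positive function $w$, put
\[
\mathcal B(w)=w\,A_{w^{-2}g_0}=\nabla^2w-\frac{|\nabla w|^2}{2w}g_0+wA_{g_0}.
\]
Let $F=2E_k^{1/k}$. This function is concave, increasing and homogeneous of degree one on the convex cone of symmetric tensors with eigenvalues in $\Gamma_k^+$. The metric $w^{-2}g_0$ is $k$-admissible with $s_k\ge1$ if and only if
\begin{equation}\label{eq:cond}
\lambda(\mathcal B(w))\in\Gamma_k^+\quad\text{and}\quad F(\mathcal B(w))\ge1/w .
\end{equation}

We work near one conic point $p$ of order $\beta$. Let $b=-\beta\in(0,1)$, $r=d_{g_0}(\cdot,p)$ and $w_1=e^{-u}$. Then $K^{-1}r^b\le w_1\le Kr^b$ for some $K$. On $\{r\le\delta\}$ define
\[
w_2=\gamma\delta^b\Big(1+\frac{r^2}{\delta^2}\Big),\qquad\gamma=\frac1{8K}.
\]
For small $\delta$,
\[
\mathcal B(w_2)=\gamma\delta^{b-2}\Big(\frac{2}{1+r^2/\delta^2}\,g_0+O(\delta^2)\Big)\ge\frac\gamma2\delta^{b-2}g_0 .
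\]
So $w_2F(\mathcal B(w_2))\ge\gamma^2\delta^{2b-2}\ge1$, and $w_2$ satisfies \eqref{eq:cond}. Also, $w_1>2w_2$ near $r=\delta$, and $w_2>2w_1$ near $p$.

Choose a smooth convex function $h$ with $h(t)\ge|t|$, and $h(t)=|t|$ for $|t|\ge1/3$. Put
\[
\Theta(t_1,t_2)=\frac{t_1+t_2}2\Big(1+h\Big(\frac{t_1-t_2}{t_1+t_2}\Big)\Big),\qquad t_1,t_2>0 .
\]
Then $\Theta$ is convex and homogeneous of degree one. It satisfies $\Theta\ge\max(t_1,t_2)$, with equality when $t_1/t_2\notin(1/2,2)$. It is nondecreasing in each variable, being convex in that variable and constant when the variable is small.

Let $w=\Theta(w_1,w_2)$, and let $\theta_1,\theta_2\ge0$ be the partial derivatives of $\Theta$ at $(w_1,w_2)$. Then
\[
w=\sum\theta_iw_i,\qquad\nabla w=\sum\theta_i\nabla w_i,\qquad\nabla^2w\ge\sum\theta_i\nabla^2w_i .
\]
Since $w\ge\max(w_1,w_2)$, we have $\theta_1+\theta_2\ge1$. The Cauchy--Schwarz inequality gives $|\nabla w|^2/w\le\sum\theta_i|\nabla w_i|^2/w_i$. Hence $\mathcal B(w)\ge\sum\theta_i\mathcal B(w_i)$. So $\lambda(\mathcal B(w))\in\Gamma_k^+$, and
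\[
F(\mathcal B(w))\ge\sum\frac{\theta_i}{w_i}\ge\frac{(\theta_1+\theta_2)^2}w\ge\frac1w .
\]
The function $w$ equals $w_2$ near $p$ and $w_1$ near $r=\delta$. Making this change at each conic point defines $g_\delta=w^{-2}g_0\le g$.

The $g$-diameter and the $g$-volume of each ball $\{r\le\delta\}$ tend to zero, because $b<1$. This gives the stated convergence.
\end{proof}

\section{Proof of main theorems}

We first prove the estimate that controls the diameter when $k=n/2$.

\begin{thm}\label{thm:ball}
Let $n=2k\ge4$ and $(M,g)\in\mathcal M_k^n$. If $p,z\in M$ and $D=d(p,z)>0$, then
\[
\Vol(B(p,2D))\le C\,D^{-\frac n{n-2}} .
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:alg}(a), $Ric>0$. Let $B$ and $Z$ be as in Lemma \ref{lem:long}. Suppose that $Z$ contains a vector $v$ based at $x$. Then $\rho_1(x)\le CD^{-2}$. Proposition \ref{prop:alg}(c) gives $R(x)^{k-1}\ge cD^2$, and then
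\[
\rho_2(x)\ge cD^{\frac2{k-1}} .
\]
Fix an eigenvector for $\rho_1(x)$, and let $v^\perp$ be the component of $v$ orthogonal to it. Since $\rho_2|v^\perp|^2\le Ric(v,v)\le CD^{-2}$, we get
\[
|v^\perp|\le CD^{-\frac k{k-1}}=CD^{-\frac n{n-2}} .
\]
So the part of $Z$ over $x$ has spherical measure at most $CD^{-n(n-1)/(n-2)}$. By Lemma \ref{lem:long},
\[
\Vol(B)^2\le C\,D^{n-\frac{n(n-1)}{n-2}}\Vol(B)=C\,D^{-\frac n{n-2}}\Vol(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start with (2). By Proposition \ref{prop:alg}(a) and Proposition \ref{prop:det},
\begin{equation}\label{eq:chain}
\Vol(M,g)^2\le|S^n|\int_M\Delta^{-1/2}\,dv\le|S^n|\int_Ms_k^{-\frac n{2k}}\,dv .
\end{equation}
Round spheres give equality. Conversely, if equality holds in \eqref{eq:main}, then $Ric$ is a multiple of $g$ at every point. By Schur's lemma, $Ric=(n-1)a\,g$ for a constant $a>0$. Equality then reads $\Vol(M,g)=a^{-n/2}|S^n|$, so $M$ is a round sphere by the rigidity in Bishop's theorem.

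Now let $(M,g)\in\mathcal M_k^n$. If $k>n/2$, then $Ric\ge cg$ by Proposition \ref{prop:alg}(b). By Myers' theorem, $M$ is compact and $\diam M\le C$. If $k=n/2$ and $M$ were noncompact, we could fix $p$ and let $D\to\infty$ in Theorem \ref{thm:ball}. This would give $\Vol(B(p,1))=0$. So $M$ is compact in this case too.

Since $s_k\ge1$, inequality \eqref{eq:main} gives $\Vol(M,g)\le|S^n|$. Equality forces $s_k\equiv1$ and equality in \eqref{eq:main}, so that $(M,g)$ is the unit sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
For smooth metrics, \eqref{eq:voldiam} is Theorem \ref{thm:ball} with $D=\diam M$. By Lemma \ref{lem:smooth}, both \eqref{eq:voldiam} and the bound $\Vol(M,g)\le|S^n|$ extend to conic metrics.

Write $V=\Vol(M,g)$ and $D=\diam(M,g)$. For a smooth metric, the Bishop--Gromov inequality and \eqref{eq:voldiam} give
\begin{equation}\label{eq:noncollapse}
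\Vol(B(x,r))\ge V\Big(\frac rD\Big)^n\ge c\,V^{n-1}r^n,\qquad 0<r\le D .
\end{equation}
By Lemma \ref{lem:smooth}, this also holds for conic metrics.

Suppose that $v_i$ is continuous at $p_i$. Then the ratio of $g$ to a constant multiple of $|x|^{2\beta_i}|dx|^2$, in normal coordinates of $g_0$, tends to $1$ at $p_i$. The latter metric is the cone over the $(n-1)$-sphere of radius $1+\beta_i$. Hence
\[
\lim_{r\to0}r^{-n}\Vol(B(p_i,r))=\frac{|S^{n-1}|}n(1+\beta_i)^{n-1}.
\]
By \eqref{eq:noncollapse}, $V\le C(1+\beta_i)$. This proves (1).

For (2), use Lemma \ref{lem:smooth} to replace $g_l$ by a smooth metric in $\mathcal M^n_k$ whose distance function and volume differ from those of $g_l$ by less than $1/l$. These metrics have $Ric>0$. For large $l$ their volumes are bounded below, so their diameters are bounded by \eqref{eq:voldiam}. Theorem \ref{thm:cited}(a) finishes the proof.
\end{proof}

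Let us check the claim of optimality made after Theorem \ref{thm:compact}. For $n=2k$ and $0<a<1$, the football with two points of order $a-1$ is $dr^2+f(r)^2g_{S^{n-1}}$, where
\[
-f''(1-f'^2)^{k-1}=f^{n-1},\qquad f(0)=0,\quad f'(0)=a .
\]
This equation is $s_k=1$. It has the first integral $(1-f'^2)^k=f^n+(1-a^2)^k$. Thus $|f'|\le a$ and $\max f\ge a^{2/n}$, and
\[
\Vol=2|S^{n-1}|\int_0^a(1-t^2)^{k-1}dt\ge ca,\qquad\diam\ge2a^{-\frac{n-2}n}.
\]
Letting $a\to0$, we see that both estimates in Theorem \ref{thm:compact}(1) have the correct order.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Fix $k\ge n/2$, and let $(M_l,g_l)\in\mathcal M_k^n$ have volumes $V_l\to|S^n|$. It suffices to show that the conclusions hold along a subsequence, for large $l$.

The diameters are bounded, by Myers' theorem if $k>n/2$ and by \eqref{eq:voldiam} if $k=n/2$. We have $\Delta\ge1$ on $M_l$, and the first inequality in \eqref{eq:chain} gives
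\[
\int_{M_l}\big(1-\Delta^{-1/2}\big)\,dv\le V_l-\frac{V_l^2}{|S^n|}\to0 .
\]
So $\Vol\{\Delta>1+\delta\}\to0$ for every $\delta>0$. By Proposition \ref{prop:alg}(d), it follows that $\Vol\{\rho_1<n-1-\epsilon\}\to0$ for every $\epsilon>0$. Since $\rho_1>0$ everywhere,
\[
\int_{M_l}(n-1-\rho_1)_+^n\,dv\to0 .
\]
By Theorem \ref{thm:cited}(a) and (b), a subsequence converges to an $RCD(n-1,n)$ space $(X,\mathcal H^n)$ with $\mathcal H^n(X)=|S^n|$. By Theorem \ref{thm:cited}(c), $X=S^n$. By Theorem \ref{thm:cited}(a) again, $M_l$ is diffeomorphic to $S^n$ for large $l$.

Finally, $R\ge n(n-1)$ on $M_l$ by Proposition \ref{prop:alg}(b). Hence
\[
Y(M_l,[g_l])\ge\inf_{f\ne0}\frac{\int_{M_l}\big(\frac{4(n-1)}{n-2}|\nabla f|^2+n(n-1)f^2\big)\,dv}{\|f\|^2_{L^{2n/(n-2)}}}.
\]
By Theorem \ref{thm:cited}(d), the right hand side converges to the same infimum on $S^n$, which is $Y(S^n)$.
\end{proof}

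\begin{proof}[Proof of Corollary \ref{cor:Lambda}]
The universal cover of a manifold in $\mathcal M^n_k$ is again in $\mathcal M^n_k$. So the first inequality follows from Theorem \ref{thm:main}(1). The last statement follows from Theorem \ref{thm:sphere}.

The conformal sphere has $\Lambda_k=|S^n|$, since it contains the unit round metric. Conversely, suppose that $\Lambda_k(M,[g])=|S^n|$. Applying Theorem \ref{thm:sphere} to a maximizing sequence in $[g]$, we get $Y(M,[g])\ge Y(S^n)$. By the theorem of Aubin and Schoen (see \cite{LP}), $(M,[g])$ is the conformal sphere.
\end{proof}

We conclude with Proposition \ref{prop:fail}. The proof adds a rapidly oscillating term to the metric; see \cite{ART} for perturbations of this kind in the study of scalar curvature.

\begin{proof}[Proof of Proposition \ref{prop:fail}]
Choose a metric $g$ conformal to the round one and $C^2$ close to it, such that $A_g>0$ everywhere and $A_g$ is not a multiple of $g$ at some point $o$. Since $g$ is conformally flat and $n=2k$, we have $\int s_k\,dv=|S^n|$ by \cite{V1}.

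Near $o$, choose a function $t$ with $\nabla t\neq0$, and an orthonormal coframe $\omega_1,\dots,\omega_n$ with $\omega_n=dt/|\nabla t|$. We arrange that $A_g=\sum\lambda_i\omega_i^2$ at $o$, with $\lambda_1\ne\lambda_2$. For a constant $b$, put
\[
H=\omega_1^2-\omega_2^2+b\,\omega_n^2 .
\]
At $o$, the coefficient of $z^2$ in the polynomial $\sigma_k(A_g+zH)$ is
\[
-\sigma_{k-2}(\lambda_3,\dots,\lambda_n)+b\,(\lambda_2-\lambda_1)\,\sigma_{k-3}(\lambda_3,\dots,\lambda_{n-1}).
\]
Since $k\ge3$ and all $\lambda_i>0$, we can fix $b$ so that this coefficient is positive at $o$, and hence near $o$.

Let $\chi\not\equiv0$ be a smooth function supported near $o$, and define
\[
g_\epsilon=g+\frac{2\epsilon^2\chi}{|\nabla t|^2}\cos\frac t\epsilon\,\Big((n-2)(\omega_1^2-\omega_2^2)+b\,g\Big).
\]
As $\epsilon\to0$, we have $g_\epsilon-g=O(\epsilon)$ in $C^1$. Up to $O(\epsilon)$, the curvature changes only through the terms in which two derivatives fall on the cosine. The tensor $\omega_1^2-\omega_2^2$ is trace free and annihilates $\nabla t$. So it contributes $(n-2)\chi\cos(t/\epsilon)(\omega_1^2-\omega_2^2)$ to $Ric$ and nothing to $R$. The conformal term contributes $b\chi\cos(t/\epsilon)\,\omega_n^2$ to the Schouten tensor. Hence
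\[
A_{g_\epsilon}=A_g+\chi\cos\frac t\epsilon\,H+O(\epsilon).
\]
By the Riemann--Lebesgue lemma,
\[
\lim_{\epsilon\to0}\int\sigma_k(A_{g_\epsilon})\,dv_{g_\epsilon}
=\int\frac1{2\pi}\int_0^{2\pi}\sigma_k(A_g+\chi\cos\tau\,H)\,d\tau\,dv_g .
\]
Odd powers of $\cos\tau$ average to zero, and the quadratic term is positive where $\chi\ne0$. So if $\sup|\chi|$ is small, the right hand side exceeds $\int\sigma_k(A_g)\,dv_g$. Taking first $\sup|\chi|$ and then $\epsilon$ small, we also make $g_\epsilon$ as close to $g$ in $C^2$ as we wish. In particular $A_{g_\epsilon}>0$, so $g_\epsilon$ is $k$-admissible, and $\int s_k(g_\epsilon)\,dv_{g_\epsilon}>|S^n|$.
\end{proof}

\begin{thebibliography}{CGY2}

\bibitem[ART]{ART} F. Aliouane, L. Rifford and M. Theilli\`ere, \emph{Almost prescribing scalar curvature by mixed convex integration}, arXiv:2505.08384.

\bibitem[Br]{Br} H. Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Ph.D. thesis, Stanford University, 1997.

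\bibitem[BF]{BF} A. R. Brown and M. H. Freedman, \emph{Enhanced Bishop--Gromov theorem}, preprint, 2022.

\bibitem[CGY1]{CGY1} S.-Y. A. Chang, M. Gursky and P. Yang, \emph{An a priori estimate for a fully nonlinear equation on four-manifolds}, J. Anal. Math. 87 (2002), 151--186.

\bibitem[CGY2]{CGY2} S.-Y. A. Chang, M. Gursky and P. Yang, \emph{A conformally invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES 98 (2003), 105--143.

\bibitem[CHY]{CHY} S.-Y. A. Chang, Z.-C. Han and P. Yang, \emph{Classification of singular radial solutions to the $\sigma_k$ Yamabe equation on annular domains}, J. Differential Equations 216 (2005), 482--501.

\bibitem[CC]{CC} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem[DG]{DG} G. De Philippis and N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018), 613--650.

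\bibitem[FW1]{FW1} H. Fang and W. Wei, \emph{$\sigma_2$ Yamabe problem on conic 4-spheres}, arXiv:1810.05073.

\bibitem[FW2]{FW2} H. Fang and W. Wei, \emph{$\sigma_2$ Yamabe problem on conic spheres II: boundary compactness of the moduli}, arXiv:1909.13418.

\bibitem[GVW]{GVW} P. Guan, J. Viaclovsky and G. Wang, \emph{Some properties of the Schouten tensor and applications to conformal geometry}, Trans. Amer. Math. Soc. 355 (2003), 925--933.

\bibitem[GW]{GW} P. Guan and G. Wang, \emph{Geometric inequalities on locally conformally flat manifolds}, Duke Math. J. 124 (2004), 177--212.

\bibitem[Gu]{Gu} M. Gursky, \emph{The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE}, Comm. Math. Phys. 207 (1999), 131--143.

\bibitem[GV1]{GV1} M. Gursky and J. Viaclovsky, \emph{Volume comparison and the $\sigma_k$-Yamabe problem}, Adv. Math. 187 (2004), 447--487.

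\bibitem[GV2]{GV2} M. Gursky and J. Viaclovsky, \emph{Prescribing symmetric functions of the eigenvalues of the Ricci tensor}, Ann. of Math. 166 (2007), 475--531.

\bibitem[HLT]{HLT} Z.-C. Han, Y. Y. Li and E. Teixeira, \emph{Asymptotic behavior of solutions to the $\sigma_k$-Yamabe equation near isolated singularities}, Invent. Math. 182 (2010), 635--684.

\bibitem[Ke1]{Ke1} C. Ketterer, \emph{Cones over metric measure spaces and the maximal diameter theorem}, J. Math. Pures Appl. 103 (2015), 1228--1275.

\bibitem[Ke2]{Ke2} C. Ketterer, \emph{Stability of metric measure spaces with integral Ricci curvature bounds}, J. Funct. Anal. 281 (2021).

\bibitem[Kw]{Kw} K.-K. Kwong, \emph{An improved volume bound under Ricci and scalar curvature lower bounds}, preprint.

\bibitem[LP]{LP} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987), 37--91.

\bibitem[LN]{LN} Y. Y. Li and L. Nguyen, \emph{A compactness theorem for a fully nonlinear Yamabe problem under a lower Ricci curvature bound}, J. Funct. Anal. 266 (2014), 3741--3771.

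\bibitem[Ma]{Ma} S. M. Malamud, \emph{Inverse spectral problem for normal matrices and the Gauss--Lucas theorem}, Trans. Amer. Math. Soc. 357 (2005), 4043--4064.

\bibitem[NV]{NV} F. Nobili and I. Y. Violo, \emph{Rigidity and almost rigidity of Sobolev inequalities on compact spaces with lower Ricci curvature bounds}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem[Pe]{Pe} R. Pereira, \emph{Differentiators and the geometry of polynomials}, J. Math. Anal. Appl. 285 (2003), 336--348.

\bibitem[V1]{V1} J. Viaclovsky, \emph{Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. 101 (2000), 283--316.

\bibitem[V2]{V2} J. Viaclovsky, \emph{Conformal geometry and fully nonlinear equations}, in: Inspired by S. S. Chern, Nankai Tracts Math. 11, World Scientific, 2006, 435--460.

\end{thebibliography}
\end{document}
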